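\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{definition}[equation]{Definition}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ol}[1]{\overline{#1}}
\begin{document}

\title[A square-root vanishing curve]
{Periodic families in the Adams--Novikov spectral sequence have a
square-root vanishing curve}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that, at every prime and every height $n$, a $v_n$-periodic
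class in the $d$-stem of a finite type $n$ spectrum has Adams--Novikov
filtration at most $d^{1/2+o(1)}$.  For such classes, this is the upper
bound predicted by the Hopkins--Smith vanishing conjecture.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec-intro}

Fix a prime $p$, let $F$ be a finite $p$-local spectrum of type
$n \geq 1$, and let $v$ be a $v_n$-self map of $F$.  We prove that the
classes in $\pi_* F$ which are not killed by a power of $v$ lie below a
square-root curve in the Adams--Novikov spectral sequence, up to a
logarithmic factor.

\begin{definition}
For a spectrum $Z$, a class in $\pi_*(F \wedge Z)$ is \emph{periodic}
if its image in $\pi_*(v^{-1}F \wedge Z)$ is nonzero.

For a ring spectrum $E$, write $\ol{E}$ for the fiber of the unit
$S \to E$.  The \emph{$E$-exponent} $\exp_E(Z)$ is the least $e$ for
which $\ol{E}^{\wedge e} \wedge Z \to Z$ is null, or $\infty$ if there
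is no such $e$.
\end{definition}

As usual, $X(m)$ denotes the Thom spectrum of
$\Omega SU(m) \to \Omega SU \simeq BU$.

\begin{theorem}\label{thm-main}
Let $F$ and $v$ be as above, and put $c = 1 + 2\log_2 n$.  There is a
constant $C$, depending only on $F$, with the following properties.
\begin{itemize}
\item[(i)] For all $m \geq 2$, we have
$\exp_{X(m)}(v^{-1}F) \leq C m (\log m)^{c}$.
\item[(ii)] For every $(-1)$-connected spectrum $Z$ and every
$d \geq 2$, each periodic class in $\pi_d(F \wedge Z)$ has
Adams--Novikov filtration at most $C \sqrt{d}\, (\log d)^{c/2}$.
\end{itemize}
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(a)] Part (i) gives a horizontal vanishing line in the
$X(m)$-based Adams spectral sequence for $v^{-1}F \wedge Z$, and it
bounds both the height of the line and the page on which it appears.
\item[(b)] If $F$ is a ring spectrum, then the bound in (ii) also
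applies to the elements of $\pi_d S$ with nonzero image in $v^{-1}F$.
\item[(c)] The constant grows with $F$.  So we do not obtain a bound
for all of $\pi_d S$, and the full conjecture described below is not
proved here.  We also prove no lower bounds.
\end{itemize}
\end{remark}

Let $g(d)$ be the largest Adams--Novikov filtration of a nonzero element
in the first $d$ stable stems.  The nilpotence theorem \cite{dhs} implies
that $g(d) = o(d)$; this is due to Hopkins and Smith, and a proof appears
in \cite{mathew}.  The argument rests on the genericity of vanishing
lines \cite{hps}, and it gives no rate.  Hopkins and Smith conjectured
that $g(d) = d^{1/2+o(1)}$; see \cite[Conjecture 2.2]{burklund-big}.

The exponent $\frac12$ comes from heuristics about the telescope
conjecture, that is, about periodic classes.  A class in
$\pi_*(F\wedge Z)$ which survives $K(n)$-localization has bounded
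filtration.  If a periodic class $x$ does not survive, then the
filtration of $v^k x$ tends to infinity, and the differentials
conjectured by Mahowald, Ravenel, and Shick \cite{mrs} suggest that such
families follow parabolas.  By Burklund, Hahn, Levy, and Schlank
\cite{bhls}, such families exist, for suitable $Z$, whenever $n \geq 2$.
The best upper bound for them that we know of in the literature is
$o(d)$.

Our proof uses the spectra $y(n)$ and the triple loop spaces of
\cite{mrs}, Euler class arguments in the style of \cite{mnn}, and Galois
theory.  Carmeli, Schlank, and Yanovski \cite{csy} lifted the finite
abelian Galois extensions of the $K(n)$-local sphere to the telescopic
sphere.  Burklund, Clausen, and Levy have announced that all finite
Galois extensions lift, and that the Galois closure is again Morava
$E$-theory; see the reports in \cite{keidar, cgt}.
Lemma~\ref{lemma-cover} is a quantitative statement of that kind, at a
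finite level and modulo an ideal.  We prove it directly, without using
the announced results.

\section{Proof of Theorem~\ref{thm-main}}
\label{sec-proof}

The obstacle to a bound like (i) is that exponents multiply along a
tower of ring spectra.  Climbing from $S$ to $X(m)$ one stage at a time,
as in the proof of the nilpotence theorem, therefore loses too much.  We
replace $X(m)$ by a finite Galois extension of a telescope.  Its Galois
group has a very short filtration with abelian quotients, and Euler
classes give a good bound for each abelian step.

We begin with notation and standard facts.  Everything is $p$-local,
$q = p^n$, and $H = H\F_p$.  A spectrum is \emph{$j$-connective} if its
homotopy vanishes below degree $j$.

Exponents are subadditive in cofiber sequences, and they do not increase
when one passes to a retract or smashes with another spectrum.  We have
$\exp_E(Z) \leq 1$ exactly when $Z$ is a retract of some $E \wedge Z'$.
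We have $\exp_E(Z) < \infty$ exactly when $Z$ lies in the thick ideal
generated by $E$, and in that case $E \wedge Z = 0$ forces $Z = 0$.  See
\cite[Section 2]{mathew}.  In particular, the spectra $Z$ satisfying
\begin{equation}\label{eqn-generic}
\exp_{X(m)}(Z) = O\bigl(m (\log m)^c\bigr)
\end{equation}
form a thick ideal.

The spectra $X(m)$ are $\EE_2$-rings with colimit $MU$, and $MU/X(m)$ is
$2m$-connective.  If $E$ is complex oriented, or if $E = X(m')$ with
$m' \geq m$, then $E_*X(m) = E_*[b_1, \dots, b_{m-1}]$; see \cite{dhs}.
Let $v_j \in MU_*$ be the coefficient of $x^{p^j}$ in the $p$-series,
and let $I_n = (v_0, \dots, v_{n-1})$.  We fix polynomial generators of
$MU_*$ which include $v_1, v_2, \dots$.

By the Hopkins--Mahowald theorem, $H$ is the Thom spectrum of a double
loop map $\Omega^2 S^3 \to BGL_1 S$.  Its restriction to
$\Omega J_{q-1}S^2$, where $J$ denotes the James construction, has an
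$\EE_1$ Thom spectrum $y(n)$.  From \cite{mrs} we need the following.
The cofiber of $y(n) \to H$ is $(2q-1)$-connective, we have
\[
MU_* y(n) = (MU_*/I_n)[t_1, \dots, t_n], \qquad |t_j| = 2p^j - 2,
\]
and the kernel of $MU_*y(n) \to MU_*H$ is generated by the $v_j$.

Let $X = X(p^k)$ with $k \geq n$.  Then $v_0, \dots, v_{n-1}$ lift to
$\pi_*X$, and we put
\[
X/I_n = X/v_0 \wedge_X \dots \wedge_X X/v_{n-1}.
\]
These classes vanish in the $X$-algebra $y(n) \wedge X$, so its unit
extends over each $X/v_j$, and hence over $X/I_n$.  The $t_j$ lift to
$\pi_*(y(n) \wedge X)$.  Multiplying by the monomials $t^\lambda$ gives
a map of $X$-modules
\begin{equation}\label{eqn-split}
\bigvee_{\lambda} \Sigma^{|t^\lambda|} X/I_n \longrightarrow
y(n) \wedge X.
\end{equation}
This is an equivalence, since it becomes one after applying
$- \wedge_X MU$.

By \cite{burklund-moore}, there is a generalized Moore spectrum $V$ of
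type $n$ which is an $\EE_2$-ring.  Its telescope is $L_n^f V$.  The
wedge $\bigvee_{j \in \Z} S^{2j}$ is an $\EE_2$-ring, being the Thom
spectrum of $\Omega^2 BU(1) \to \Omega^2 BU$.  We define $\EE_2$- and
$\EE_1$-rings, respectively, by
\[
T = L_n^f V \wedge \bigvee_{j \in \Z} S^{2j}, \qquad
Y = T \wedge y(n).
\]

Finally, let $\cE$ be the Morava $E$-theory of the height $n$ Honda
formal group over $\F_q$.  The endomorphism ring $\cO$ of this formal
group is free of rank $n^2$ over $\Z_p$.  The group
$\G = \cO^\times \rtimes \mathrm{Gal}(\F_q/\F_p)$ acts on $\cE$, and it
has open normal subgroups $U_\ell = 1 + p^\ell \cO$ for $\ell \geq 1$.

The next three lemmas are proved in
Sections~\ref{sec-finite}--\ref{sec-cover}.

\begin{lemma}\label{lemma-finite}
For every $m$, the spectrum $T$ has finite $X(m)$-exponent.  Hence so
does every $T$-module.
\end{lemma}

\begin{lemma}\label{lemma-v}
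If $k \geq n$, then the image of $\pi_*(X(p^k)/I_n) \to MU_*/I_n$
contains an indecomposable element of degree $2p^{k+n}-2$.
\end{lemma}

\begin{lemma}\label{lemma-cover}
Let $\ell \geq 2$ and $G = \G/U_\ell$.  There is a spectrum $R$ with an
action of $G$ such that
\begin{itemize}
\item[(a)] $(R \wedge Z)^{hG} \simeq T \wedge Z$ for every $T$-module
$Z$; and
\item[(b)] $R \wedge y(n)$ has $X(p^{n\ell-1})$-exponent at most $1$.
\end{itemize}
\end{lemma}

(Lemma~\ref{lemma-v} is used only to prove
Lemma~\ref{lemma-cover}(b).  It says that, modulo $I_n$ and
decomposables, $X(p^k)$ already contains $v_{k+n}$.)

Here is the estimate for an abelian step.

\begin{lemma}\label{lemma-euler}
Let $\Pi = (\Z/p^a)^r$.  There is a finite free $\Pi$-complex $K$, of
dimension less than $2rq^a$, such that $Y$ with the trivial action is a
retract of $K_+ \wedge Y$ in spectra with $\Pi$-action.
\end{lemma}

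\begin{proof}
We first work in spectra with an action of the circle.  Let $L$ be the
standard character, and write $a_W \colon S^0 \to S^W$ for the Euler
class of a representation $W$.  Consider the cofiber sequence of Thom
spectra
\[
(\mathbb{C}P^{q-1})^{-L^p} \to (\mathbb{C}P^{\infty})^{-L^p} \to
(\mathbb{C}P^{\infty})^{qL-L^p}.
\]
The class $a_{L^p}$ gives a map from the middle term to $y(n)$, which is
null in $H$ because $c_1(L^p)$ is divisible by $p$.  The first term has
dimension $2q-4$, so the restriction of this map to it is null.  Thus
there is an equivariant map
\[
\theta \colon S^{qL} \to S^{L^p} \wedge y(n), \qquad
\theta \circ a_{qL} = a_{L^p}.
\]
After smashing with $MU$, this equation reads $\theta(x) x^q = [p](x)$.
So the underlying class of $\theta$ in $\pi_{2q-2}y(n)$ has Hurewicz
image $v_n$.  It is therefore a unit in $\pi_*(Y \wedge MU)$, and hence
in $\pi_*(Y \wedge X(m))$ for some $m$.  By Lemma~\ref{lemma-finite},
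multiplication by it is an equivalence on $Y$.

Write $W \sim W'$ if $S^W \wedge Y$ and $S^{W'} \wedge Y$ are equivalent
under $Y$.  We have shown that $qL \sim L^p$.  The relation is preserved
by adding a common summand and by restricting along homomorphisms, so
$q^a L \sim L^{p^a}$.  Now restrict to $\Z/p^a$.  The character
$L^{p^a}$ becomes trivial, so $a_{q^aL} \wedge Y$ is null.  Hence
$S(q^aL)_+ \wedge Y \to Y$ has a section, where $S(q^aL)$ is the unit
sphere.  Take $K$ to be the product of $r$ such spheres.
\end{proof}

We also need to compare two Adams filtrations.  A related comparison
appears in \cite[Appendix B]{bhs}.

\begin{lemma}\label{lemma-compare}
Let $Z$ be $0$-connective.  If $x \in \pi_d Z$ has Adams--Novikov
filtration at least $s$, then it has $X(m)$-Adams filtration at least
$s - \lfloor d/(2m-1) \rfloor$.
\end{lemma}

\begin{proof}
Write $X = X(m)$ and $j_0 = \lfloor d/(2m-1) \rfloor$; we may assume
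$j_0 < s$.  For $M = \ol{MU}$ or $M = S$, regard $\ol{X} \to M$ as a
filtration with stages $0$ and $1$, and let
\[
\ol{X}^{\wedge s} = W^s_0(M) \to W^s_1(M) \to \dots \to W^s_s(M) =
M^{\wedge s}
\]
be its $s$th smash power.  The $j$th quotient is a wedge of copies of
$(M/\ol{X})^{\wedge j} \wedge \ol{X}^{\wedge (s-j)}$.  For
$M = \ol{MU}$ this is $j(2m-1)$-connective.  So $x$ lifts to
$W^s_{j_0}(\ol{MU}) \wedge Z$, and hence to $W^s_{j_0}(S) \wedge Z$.

It now suffices to show that, for $M=S$ and $j<s$, the map
$W^s_j \to W^s_{j+1}$ is null after smashing with $X$.  The map
$X \wedge \ol{X} \to X$ is null, so as a filtered spectrum it is the
wedge of $X \wedge \ol{X} \to 0$ and $0 \to X$.  Therefore
\[
X \wedge W^s_j \simeq
\bigl(X \wedge \ol{X} \wedge W^{s-1}_j/W^{s-1}_{j-1}\bigr) \vee
\bigl(X \wedge W^{s-1}_{j-1}\bigr),
\]
compatibly with the maps which increase $j$.  These maps are null on the
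first summand, and they are null on the second by induction on $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
(i): Given $m$, let $\ell \geq 2$ be minimal with $p^{n\ell-1} \geq m$,
so that $q^\ell = O(m)$.  Take $G$ and $R$ from Lemma~\ref{lemma-cover}.
For a subgroup $G'$ of $G$, put
\[
e(G') = \exp_{X(m)}\bigl((R \wedge Y)^{hG'}\bigr).
\]
There is a ring map $X(m) \to X(p^{n\ell-1})$, so the lemma gives
$e(1) \leq 1$.  It also gives $e(G) = \exp_{X(m)}(T \wedge Y)$.

Suppose that $G''$ is normal in $G'$, with quotient $(\Z/p^a)^r$.  By
Lemma~\ref{lemma-euler}, $(R \wedge Y)^{hG'}$ is a retract of
$(R \wedge K_+ \wedge Y)^{hG'}$.  The skeleta of $K$ filter the latter
with at most $2rq^a$ quotients, each a finite wedge of suspensions of
$(R \wedge Y)^{hG''}$.  Thus
\begin{equation}\label{eqn-step}
e(G') \leq 2rq^a \, e(G'').
\end{equation}
If instead the quotient has order prime to $p$, then the transfer shows
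that $e(G') \leq e(G'')$.  Since $\G/U_1$ is a fixed finite solvable
group, we get $e(G) \leq C_0 \, e(U_1/U_\ell)$ with $C_0$ independent of
$\ell$.

For $a \leq b \leq 2a$ we have $U_a/U_b \cong (\Z/p^{b-a})^{n^2}$.  Apply
\eqref{eqn-step} along the chain
$U_1 \supset U_2 \supset U_4 \supset \dots \supset U_\ell$, which has
$\lceil \log_2 \ell \rceil$ steps.  The result is
\[
e(G) \leq C_0 \, (2n^2)^{\lceil \log_2 \ell \rceil} q^{\ell-1}
= O(\ell^c q^\ell) = O\bigl(m (\log m)^c\bigr).
\]
So $T \wedge Y$ satisfies \eqref{eqn-generic}, and so does its retract
$Y$.

It remains to see that $v^{-1}F$ lies in the thick ideal generated by
$Y$.  Fix $X = X(p^k)$, with $k \geq n$ so large that
$v_0, \dots, v_{n-1}$ are nilpotent in $\pi_*(V \wedge X)$.  By
\eqref{eqn-split}, the ideal contains $T \wedge X/I_n$.  For $j<n$, the
spectrum $T \wedge X/I_{j+1}$ is the cofiber of a nilpotent self map of
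$T \wedge X/I_j$, so the ideal contains $T \wedge X$.  By
Lemma~\ref{lemma-finite} it contains $T$, and hence $L_n^f V$.  By the
thick subcategory theorem \cite{hs}, it contains $L_n^f F = v^{-1}F$.

(ii): After suspending $F$ and changing the constant, we may assume that
$F$ is $0$-connective.  Let $x \in \pi_d(F \wedge Z)$ be periodic, of
Adams--Novikov filtration at least $s$.  Its $X(m)$-Adams filtration is
less than $\exp_{X(m)}(v^{-1}F)$.  By Lemma~\ref{lemma-compare} and
part (i),
\[
s \leq \frac{d}{2m-1} + C m (\log m)^c
\]
for all $m \geq 2$.  Now take
$m = 1 + \lceil \sqrt{d}\, (\log d)^{-c/2} \rceil$, and enlarge $C$.
\end{proof}

Part (i) also gives the nilpotence theorem with a nearly linear
exponent, after smashing with a telescope.

\begin{corollary}
Let $Z$ be a $(-1)$-connected ring spectrum, let $d \geq 2$, and suppose
that $x \in \pi_d Z$ maps to zero in $MU_d Z$.  Then
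$v^{-1}F \wedge x^e$ is null whenever $e \geq C d (\log d)^c$.
\end{corollary}

\begin{proof}
We have $X(d)_d Z = MU_d Z$.  So $x$ lifts to $\ol{X(d)} \wedge Z$, and
$x^e$ lifts to $\ol{X(d)}^{\wedge e} \wedge Z$.
\end{proof}

\section{Proof of Lemma~\ref{lemma-finite}}
\label{sec-finite}

The $K(n)$-local form of the lemma is easy.  To transfer it to the
telescope, we construct a sequence of ring spectra, each of which
generates the unit thick ideal, whose colimit satisfies the telescope
conjecture.

Let $D_k$ be the fiber of the inclusion of $S$ in the $k$-skeleton
$MU^{(k)}$, where $k \geq 2$.  Let $Q_k$ be the free $\EE_1$-ring with a
nullhomotopy of $D_k \wedge D_k \to S$.

\begin{lemma}\label{lemma-Q}
The sphere has finite $Q_k$-exponent.
\end{lemma}

\begin{proof}
We use the following known fact.  For each $\epsilon > 0$ there are a
nonzero finite complex $K$ with even cells and a number $b$ such that
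\[
\Ext^{s,d+s}_{MU_*MU}(MU_*, MU_*K) = 0 \quad \text{for }
s > \epsilon d + b.
\]
This comes from J.~Smith's construction, the Miller--Wilkerson vanishing
line, and the algebraic Novikov spectral sequence; it is the input to
the Hopkins--Smith theorem that $g(d) = o(d)$, for which see
\cite{mathew}.  Take $\epsilon = 1/(4k)$.  After changing $b$, the ring
spectrum $\End(K)$ has the same vanishing line.

As in \cite{gikr}, for a bounded below spectrum $Z$, consider the
filtered spectrum $\Gamma Z$ whose $u$th term is
$\Tot \tau_{\geq u}(Z \wedge MU^{\wedge \bullet+1})$.  Its colimit is
$Z$.  The functor $\Gamma$ is lax symmetric monoidal, and it preserves
those cofiber sequences which are short exact on $MU_*$.  Let $S^{d,s}$
be the free $\Gamma S$-module on a class of dimension $d$ in filtration
$u = d+s$.  Then $\Gamma S^d = S^{d,0}$ and
$\Sigma S^{d,s} = S^{d+1,s-1}$.  By the vanishing line,
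\[
[S^{d,s}, \Gamma \End(K)] = 0 \quad \text{for } s > \epsilon d + b.
\]

The fiber $\tilde{D}$ of $\Gamma S \to \Gamma MU^{(k)}$ is built from
cells $S^{d,1}$ with $d < k$.  Let $\tilde{Q}$ be the free
$\EE_1$-$\Gamma S$-algebra with a nullhomotopy of
$\tilde{D} \otimes \tilde{D} \to \Gamma S$.  Its colimit is $Q_k$.  Its
James filtration has quotients
$(\Sigma \tilde{D} \otimes \tilde{D})^{\otimes w}$, and these are built
from cells $S^{d,w}$ with $d \leq 2kw$.  So the $e$th tensor power of
the fiber of $\Gamma S \to \tilde{Q}$ is built from cells $S^{d,s}$ with
$s \geq 2e$ and $d \leq 2ks$.  If $e > b$, then every map from it to
$\Gamma \End(K)$ is null, since a nullhomotopy extends over each cell.

Passing to colimits, we find that $\ol{Q}_k^{\wedge e} \to S$ lifts to
$\ol{\End(K)}$.  By the thick subcategory theorem, $S$ has finite
$\End(K)$-exponent, and the lemma follows.
\end{proof}

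\begin{proof}[Proof of Lemma~\ref{lemma-finite}]
The space $SU(m)$ is a simply connected finite complex, so $X(m)$ has a
finite cell structure as an $\EE_1$-ring.  In particular it is a compact
$\EE_1$-ring.  There is an $\EE_1$-map $MU \to \cE$ by \cite{cm}, and
$\cE \wedge V$ is the colimit of the rings $\cE^{hU_\ell} \wedge V$ by
\cite{dh}.  So for some $\ell$, the spectrum
$W = \cE^{hU_\ell} \wedge V$ is an $X(m)$-module.  As $\cE^{hU_\ell}$ is
$K(n)$-locally dualizable \cite{rognes}, $W$ is a nonzero compact
$K(n)$-local spectrum.  It therefore generates the same thick
subcategory as $L_n V$; see \cite[Sections 8 and 12]{host}.

Let $Q$ be the colimit of the rings $Q_k$.  The map
$\ol{MU}^{\wedge 2} \to S \to Q$ is null, so $\exp_{MU}(Q) \leq 2$.
Since $L_n^f$ and $L_n$ agree on $MU$-modules, we have
$L_n^f Q = L_n Q$.  Thus $W \wedge Q$ is a perfect right
$L_n^f Q$-module with a left action of $X(m)$, and the thick subcategory
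that it generates contains $V \wedge L_n^f Q$.

The category of perfect $L_n^f Q$-modules is the colimit of the
categories of perfect $L_n^f Q_k$-modules.  So for large $k$, the module
$W \wedge Q$ comes from a perfect $L_n^f Q_k$-module $W_k$ whose thick
subcategory contains $V \wedge L_n^f Q_k$.  By the compactness of $X(m)$,
its action also descends to $W_k$ after we increase $k$.  Hence
$L_n^f V \wedge Q_k$ has finite $X(m)$-exponent.  By Lemma~\ref{lemma-Q}
so does $L_n^f V$, and therefore so does $T$.
\end{proof}

\section{Proof of Lemma~\ref{lemma-v}}
\label{sec-v}

Put $X = X(p^k)$, $i = k-n$, and $D = 2p^{k+n}-2$.  The degree $D$ is
outside the range in which $X$ agrees with $MU$.  We get around this by
constructing the class on an $X$-module whose bottom cell lies within
$2p^k-2$ dimensions of $D$.

We start with the loop spaces.  Recall the James--Hopf fibrations
\[
J_{p^j-1}S^{2e} \to \Omega S^{2e+1} \to \Omega S^{2ep^j+1},
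\]
in which we take the second map to be an iterate of $p$th James--Hopf
maps.  Looping one of these gives a fibration of loop spaces
\[
B' = \Omega J_{p^i-1}S^{2q} \longrightarrow B = \Omega^2 S^{2q+1}
\longrightarrow B'' = \Omega^2 S^{2p^k+1}.
\]
Let $A' \to A$ be the map of $\EE_2$-rings
$\Sigma^\infty_+ \Omega B' \to \Sigma^\infty_+ \Omega B$, and put
\[
N = A \wedge_{A'} S \simeq \Sigma^\infty_+ \Omega B''.
\]

The spectrum $y(n)$ is an $\EE_1$-$A$-algebra, with
\[
y(n) \wedge_{A'} S \simeq y(k), \qquad y(n) \wedge_A S \simeq H.
\]
To see this, view the map $\Omega S^3 \to B^2GL_1 S$ as a local system
of stable $\infty$-categories.  Its colimit over $J_{q-1}S^2$ is the
category of $y(n)$-modules.  The fibration over $\Omega S^{2q+1}$ gives
an action of $B$ on that category, that is, an action of the monoidal
category of $A$-modules.  The orbits under $B'$ and $B$ are the colimits
over $J_{p^k-1}S^2$ and $\Omega S^3$, respectively.  The truncation
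$y(n) \to H$ is a map of $A$-algebras, where $A$ acts on $H$ through its
augmentation.

By Snaith's theorem, $A$ is the free $\EE_3$-ring on $S^{2q-2}$.  So it
is graded by weight.  We use the following standard computations
\cite{clm, mrs}.  There are classes $u_j \in H_*A$, of weight $p^j$ and
degree $2qp^j-2$, whose double suspensions are nonzero in
$H_*\Omega S^{2q+1}$.  Let $\alpha_j \in H_*B$ be the suspension of
$u_j$.  For $p$ odd,
\[
H_*B = E[\alpha_0, \alpha_1, \dots] \otimes
\F_p[\beta_1, \beta_2, \dots], \qquad |\beta_j| = 2qp^j - 2,
\]
and $H_*B'$ is the subalgebra generated by the $\alpha_j$ with $j < i$
and the $\beta_j$ with $j \leq i$.  For $p = 2$, the algebra $H_*B$ is
polynomial on the $\alpha_j$, and $H_*B'$ is the subalgebra generated by
those with $j < i$.  Write $u''_j$ and $\alpha''_j$ for the analogous
classes for $B''$.  The class $u''_n$ has degree $D$.

Next we grade $A'$.  Let $A_w = \Sigma^\infty_+ \Omega^2 J_w S^{2q}$.
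This is obtained from $A_{w-1}$ by attaching one $\EE_2$-cell, of
dimension $2qw-2$.  The cell and its map to $A$ are determined by a class
in $\pi_{2qw-2}(A/A_{w-1}) \cong \Z_{(p)}$.  If $A_{w-1} \to A$ has been
graded, then this group lies in a single weight, so $A_w \to A$ is graded
as well.  The weight is $w$, because the double bar construction on $A$
is the free $\EE_1$-ring on a copy of $S^{2q}$ in weight one.  In
particular, $A' = A_{p^i-1} \to A$ is a map of graded $\EE_2$-rings.

Now let
\[
P = X[z_0, \dots, z_{i-1}],
\]
where $z_j$ has weight $p^j$ and degree $2qp^j-2$.  This is a graded
$\EE_2$-ring: it is the smash product of $X$ with the graded
$\EE_2$-rings $S[z_j]$ of \cite[Section 4.1]{hw}.  The weight $w$ parts
of $A$, $A'$, and $P$ are all $w(2q-2)$-connective.

There is a graded $\EE_2$-map $\phi \colon A' \to P$.  Indeed, the
obstruction to extending over the cell of weight $w < p^i$ lies in a sum
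of groups $\pi_j X$ with $j$ odd and $j \leq 2w-3$, and these vanish.
The class $u_j$ has nonzero coefficient on the cell of weight $p^j$, and
we may change the extension over that cell by a multiple of $z_j$.  So we
may arrange that $A' \to P \to H[z_0, \dots, z_{i-1}]$ sends $u_j$ to
$z_j$ modulo decomposables, for each $j<i$.  Base change along $\phi$
gives an $\EE_1$-ring
\[
\Lambda = y(n) \wedge_{A'} P.
\]

\begin{lemma}\label{lemma-free}
As a module over $y(n) \wedge X$, the ring $\Lambda$ is free on the
ordered monomials in classes $\gamma_1, \dots, \gamma_i$, where
$|\gamma_j| = 2qp^j - 2$.
\end{lemma}

\begin{proof}
Abbreviate $H[z_0, \dots, z_{i-1}]$ to $H[z]$.  The base change of
$\Lambda$ along $y(n) \wedge X \to H$ is the ring
$W = H \wedge_{A'} H[z]$.  We have ring maps
\[
W \longrightarrow W \wedge_{H[z]} H = H \wedge B'_+ \longrightarrow
H \wedge_{H[z]} H,
\]
and the last ring is the base change of the middle one along $W \to H$.
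The square-free monomials in $\alpha_0, \dots, \alpha_{i-1}$ map to a
basis for the homotopy of the last ring, since $\alpha_j$ maps to the
suspension of $z_j$.  By connectivity, they form a basis for $H_*B'$ as
a module over $\pi_*W$.

It follows that $\pi_*W$ is a polynomial algebra on generators of
degrees $2qp^j-2$, for $1 \leq j \leq i$.  For $p$ odd, this is because
it maps onto $H_*B'/(\alpha_0, \dots, \alpha_{i-1})$ and has the same
Poincar\'e series.  For $p = 2$, it is a graded subalgebra over which a
polynomial algebra is finite and free, so it is polynomial, and the
Poincar\'e series determines the degrees.

Thus $\Lambda$ has a cell structure over $y(n) \wedge X$ with even cells,
indexed by a basis of $\pi_*W$.  The odd homotopy of $y(n) \wedge X$
vanishes below degree $2p^k-1$, so the cells of dimension at most
$2p^k-2$ are attached trivially.  Hence the polynomial generators of
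$\pi_*W$ lift to classes $\gamma_j \in \pi_*\Lambda$.  The monomials in
these classes give a map from a free module to $\Lambda$.  It is an
equivalence after base change to $H$, so it is an equivalence.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma-v}]
We first construct the class.  The element $u''_n \in H_D N$ lies in a
Snaith summand of $\Omega^3 S^{2p^k+1}$ whose bottom cell has dimension
\[
q(2p^k-2) = D - (2q-2).
\]
Since $H/y(n)$ is $(2q-1)$-connective, $u''_n$ lifts to a class
$\zeta \in \pi_D(y(n) \wedge N)$.  The spectrum $N = A \wedge_{A'} S$
inherits a grading from $A$ and $A'$.  Let $\zeta_0$ be the component of
$\zeta$ in weight $p^k$.

Put $M = A \wedge_{A'} P$, and use a subscript $MU$ for base change along
$X \to MU$.  The $\EE_2$-cells of $A$ are even, and $P_{MU}$ has even
homotopy, so $A' \to P_{MU}$ extends over $A$.  The action of $\Omega B'$
on $P_{MU}$ therefore extends to $\Omega B$, and shearing gives an
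equivalence of right $P_{MU}$-modules $M_{MU} \simeq N \wedge P_{MU}$.
It follows that the graded map
\[
M_{MU} \longrightarrow M_{MU} \wedge_{P_{MU}} MU = N \wedge MU,
\]
induced by projecting $P_{MU}$ to weight zero, has a section as a map of
spectra.  Hence the image of $\zeta_0$ lifts to the weight $p^k$ part of
$\pi_D(y(n) \wedge M_{MU})$.

In weight $p^k$, the spectrum $M$ is $p^k(2q-2)$-connective.  So in that
weight the cofiber of $M \to M_{MU}$ has connectivity at least
\[
p^k(2q-2) + 2p^k = D + 2,
\]
and our class lifts further to $\pi_D(y(n) \wedge M)$.  Let
$\omega \in \pi_D \Lambda$ be its image under
\[
y(n) \wedge M \longrightarrow y(n) \wedge_A M = \Lambda.
\]
By Lemma~\ref{lemma-free} and \eqref{eqn-split}, $\Lambda$ is a wedge of
suspensions of $X/I_n$, indexed by the monomials in the $t_j$ and the
$\gamma_j$.  Let $w \in \pi_D(X/I_n)$ be the component of $\omega$ at the
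monomial $1$.

We claim that $w$ is indecomposable in $MU_*/I_n$.  The $t_j$ and
$\gamma_j$ have degree less than $D$, so $\omega - w$ is decomposable in
$\pi_*\Lambda_{MU}$.  It is therefore enough to show that $\omega$ has
indecomposable image under the ring map
$\Lambda_{MU} \to y(k) \wedge MU$.  That image is the image of $\zeta_0$
under $y(n) \wedge N \to y(n) \wedge_A N = y(k)$.

Let $N_0$ be the fiber of $N \to S$.  Then $y(n) \wedge_A N_0$ is the
fiber of $y(k) \to H$, so its $MU$-homology in even degrees is the ideal
$\mathfrak{v} = (v_k, v_{k+1}, \dots)$ of $MU_*y(k)$.  Likewise
$H \wedge_A N_0$ is the fiber of $H \wedge B'_+ \to H \wedge B_+$.  The
maps $y(n) \to H$ and $MU \to H$ thus give a homomorphism
\[
\mathfrak{v}_D \longrightarrow H_{D+1}B/H_{D+1}B'
\xrightarrow{\ \delta\ } \F_p,
\]
where $\delta$ maps to $H_*B''$ and takes the coefficient of the
generator $\alpha''_n$.  The first map respects the actions of
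$MU_*y(k)$ and $H_*B'$, and $\delta$ kills decomposables.  So the
composite kills every product of an element of $\mathfrak{v}$ with an
element of positive degree.

On the other hand, the composite
$H_D N_0 \to H_{D+1}B/H_{D+1}B' \to H_{D+1}B''$ is the homology
suspension, so $\delta$ is nonzero on the image of $\zeta$.  The only
algebra generator of $H_*B$ in degree $D+1$ is $\alpha_k$, so $\delta$ is
supported in weight $p^k$.  Hence $\delta$ is nonzero on the image of
$\zeta_0$.  The image of $\zeta_0$ in $\mathfrak{v}_D$ must therefore
involve $v_{k+n}$ with nonzero coefficient, which proves the claim.
\end{proof}

\section{Proof of Lemma~\ref{lemma-cover}}
\label{sec-cover}

We construct $R$ by \'etale descent, using Lemma~\ref{lemma-finite}.  We
then deduce (b) from Lemma~\ref{lemma-v} and the Leibniz rule.

We use two standard facts.  The first is the algebraic content of
Morava's change of rings theorem \cite{morava}: if $I$ is an invariant
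ideal with radical $I_n$, then
\begin{equation}\label{eqn-galois}
v_n^{-1}MU_*/I \longrightarrow \cE_*MU/I
\end{equation}
is a pro-Galois extension with group $\G$.  The second is \'etale
rigidity \cite[Section 7.5.4]{ha}: an \'etale extension of $\pi_0$ of an
$\EE_2$-ring is realized by an \'etale map of $\EE_2$-rings, and
$\EE_2$-maps out of the extension, under the base, are the same as
algebra maps on $\pi_0$.

By \eqref{eqn-galois}, and because $\pi_2 T$ contains a unit, the rings
\[
\pi_0(\cE \wedge T \wedge MU^{\wedge s+1})^{U_\ell}
\]
are $G$-Galois extensions of the rings
$\pi_0(T \wedge MU^{\wedge s+1})$, compatible with base change along the
cofaces.  Such a system amounts to a Galois extension for $s = 0$, an
isomorphism for $s = 1$, and a cocycle condition for $s = 2$.  These data
are finitely presented.  So the system is defined over the rings
$\pi_0(T \wedge X'^{\wedge s+1})$, where $X' = X(m')$ for some large
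$m'$.  By rigidity, it is realized by a semi-cosimplicial $\EE_2$-ring
$R^\bullet$ with $G$-action, \'etale over
$T \wedge X'^{\wedge \bullet+1}$.  Let $R$ be its limit.  This is an
$\EE_2$-ring under $T$, with an action of $G$.

We claim that $R \wedge X' \simeq R^0$.  As a module over the
cosimplicial $\EE_1$-ring $T \wedge X'^{\wedge \bullet+1}$, the diagram
$R^\bullet$ is compatible with base change along the cofaces.  Limits
over $\Delta$ can be computed using only the injective maps, so
$R^\bullet$ extends to a cosimplicial module, with the same limit.  Now
$R^\bullet \wedge X' \simeq R^{\bullet+1}$ is split, with totalization
$R^0$.  The spectra $Z$ for which the $\Tot$ tower of
$R^\bullet \wedge Z$ is pro-constant form a thick ideal.  This ideal
contains $X'$, so by Lemma~\ref{lemma-finite} it contains $T$.  Since
$R^\bullet$ is a retract of $R^\bullet \wedge T$, its own tower is
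pro-constant.  So its totalization commutes with smashing with $X'$, and
the claim follows.

\begin{proof}[Proof of Lemma~\ref{lemma-cover}]
(a): For any spectrum $Z'$, the claim shows that
$\pi_*(R \wedge X' \wedge Z')$ is the base change of
$\pi_*(T \wedge X' \wedge Z')$ along a $G$-Galois extension.  By Galois
descent, the map $T \wedge Z \to (R \wedge Z)^{hG}$ is an equivalence for
$Z = X' \wedge Z'$.  It is then an equivalence whenever $Z$ has finite
$X'$-exponent, and Lemma~\ref{lemma-finite} applies.

(b): Put $k = n\ell - 1$ and $X = X(p^k)$, and let
\[
\cR = \cE_*(X/I_n) = \cE_*X/I_n =
\F_q[u^{\pm 1}][b_1, \dots, b_{p^k-1}].
\]
Every element of $U_\ell$ is a power series congruent to $x$ modulo
$x^{q^\ell}$.  Since $q^\ell > p^k$, the group $U_\ell$ acts trivially on
$\cR$.

Consider the following classes in $\pi_*(X/I_n)$: the polynomial
generators of $MU_*$ of degree at most $2p^k-2$, other than
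$v_1, \dots, v_{n-1}$; and the $n$ classes which Lemma~\ref{lemma-v}
provides for $X(p^{k-n+1}), \dots, X(p^k)$.  (The lemma applies because
$k-n+1 \geq n$.)  There are $p^k$ classes in all; call them
$f_1, \dots, f_{p^k}$.

We show that their differentials form a basis for the module of K\"ahler
differentials $\Omega_{\cR/\F_p}$, which is free of rank $p^k$.  The
$f_j$ map to part of a set of polynomial generators of $MU_*/I_n$.  By
\eqref{eqn-galois}, their differentials are part of a basis for the
K\"ahler differentials of $\cE_*MU/I_n$.  That ring is a polynomial
algebra over $\cR$.  So the $df_j$ are linearly independent over every
residue field of $\cR$, and hence they form a basis.  Thus
\begin{itemize}
\item[$(*)$] a derivation on $\cR$ which kills every $f_j$ is zero.
\end{itemize}

By the construction of $R$, we have ring isomorphisms
\[
\pi_*(R \wedge MU^{\wedge s+1}) \cong
\pi_*(\cE \wedge T \wedge MU^{\wedge s+1})^{U_\ell},
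\]
compatible with the cofaces.  Since $MU_*X$ is a free summand of
$MU_*MU$, these restrict to isomorphisms with one factor of $MU$ replaced
by $X$, provided that another factor of $MU$ remains.  Galois invariants
commute with base change, so we may also reduce modulo $I_n$.  As
$U_\ell$ acts trivially on $\cR$, we obtain a ring map
\[
\psi \colon \cR \longrightarrow \pi_*(R \wedge X \wedge MU)/I_n
\]
which equalizes the two cofaces.

Let $\Phi = R \wedge y(n) \wedge X$.  The ideal $I_n$ maps to zero in
$\pi_*\Phi$, so the target of $\psi$ maps to $\pi_*(\Phi \wedge MU)$.  In
that ring:
\begin{itemize}
\item[(1)] $\psi(f_j)$ comes from $\pi_*\Phi$.  Namely, it is the
Hurewicz image of the image of $f_j$ under
$X/I_n \to y(n) \wedge X \to \Phi$.
\item[(2)] $\psi(b_j)$ is the generator $b'_j \in MU_*X$ plus a linear
combination of $1, b'_1, \dots, b'_{j-1}$ with coefficients from
$\pi_*(R \wedge MU)$.  This is the formula for a change of orientation;
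its coefficients are $U_\ell$-invariant modulo $I_n$, because $b_j$ and
all the classes $b'_i$ are.
\end{itemize}
The ring $\cR$ is finitely presented.  So we can choose $X'' = X(m'')$,
with $m'' \geq p^k$, such that $\psi$ is defined, equalizes the cofaces,
and satisfies (1) and (2), with $X''$ in place of $MU$.

Consider the $X''$-based Adams spectral sequence for $\Phi$.  It is the
spectral sequence of the cosimplicial $\EE_1$-ring
$\Phi \wedge X''^{\wedge \bullet+1}$, so it is multiplicative.  The map
$\psi$ sends $\cR$ to $E_2^{0,*}$, and its image is central in
$E_2^{*,*}$.  Indeed, an element of $\cR$ acts on cosimplicial degree $s$
from the left through the first vertex and from the right through the
last.  Its images under these two vertices agree.  They are central in
$\pi_*(\Phi \wedge X''^{\wedge s+1})$, since they come from even classes
in the homotopy commutative smash factor
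$R \wedge X \wedge X''^{\wedge s+1}$.

Suppose that the image of $\cR$ survives to $E_r$.  Then $d_r \psi$ is a
derivation from $\cR$ to the $\cR$-module $E_r^{r,*}$.  It kills the
$f_j$ by (1), so it is zero by $(*)$.  Hence the image of $\cR$ consists
of permanent cycles.  By Lemma~\ref{lemma-finite}, $\Phi$ has finite
$X''$-exponent, so each $\psi(b_j)$ is the Hurewicz image of a class
$\tilde{b}_j \in \pi_*\Phi$.

The monomials in the $\tilde{b}_j$ define a map of
$R \wedge y(n)$-modules
\[
\bigvee_{\lambda} \Sigma^{|b^\lambda|} R \wedge y(n) \longrightarrow
R \wedge y(n) \wedge X.
\]
By (2), it is an equivalence after smashing with $X''$.  Its cofiber is a
$T$-module, so Lemma~\ref{lemma-finite} shows that it is an equivalence.
In particular, $R \wedge y(n)$ is a retract of $R \wedge y(n) \wedge X$.
\end{proof}

\begin{thebibliography}{BHLS23}

\bibitem[Bur22a]{burklund-big}
R.~Burklund, \emph{How big are the stable homotopy groups of spheres?},
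with an appendix joint with A.~Senger, arXiv:2203.00670.

\bibitem[Bur22b]{burklund-moore}
R.~Burklund, \emph{Multiplicative structures on Moore spectra},
arXiv:2203.14787.

\bibitem[BHLS23]{bhls}
R.~Burklund, J.~Hahn, I.~Levy, and T.~M. Schlank, \emph{$K$-theoretic
counterexamples to Ravenel's telescope conjecture}, arXiv:2310.17459.

\bibitem[BHS23]{bhs}
R.~Burklund, J.~Hahn, and A.~Senger, \emph{On the boundaries of highly
connected, almost closed manifolds}, Acta Math. \textbf{231} (2023).

\bibitem[CSY24]{csy}
S.~Carmeli, T.~M. Schlank, and L.~Yanovski, \emph{Chromatic cyclotomic
extensions}, Geom. Topol. \textbf{28} (2024), 3511--3564.

\bibitem[CM15]{cm}
S.~G. Chadwick and M.~A. Mandell, \emph{$E_n$ genera}, Geom. Topol.
\textbf{19} (2015).

\bibitem[CGT26]{cgt}
\emph{Chromatic Galois theory}, preprint, arXiv:2612.36482.

\bibitem[CLM76]{clm}
F.~R. Cohen, T.~J. Lada, and J.~P. May, \emph{The homology of iterated
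loop spaces}, Lecture Notes in Math., vol.~533, Springer, 1976.

\bibitem[DH04]{dh}
E.~S. Devinatz and M.~J. Hopkins, \emph{Homotopy fixed point spectra for
closed subgroups of the Morava stabilizer groups}, Topology \textbf{43}
(2004), 1--47.

\bibitem[DHS88]{dhs}
E.~S. Devinatz, M.~J. Hopkins, and J.~H. Smith, \emph{Nilpotence and
stable homotopy theory I}, Ann. of Math. \textbf{128} (1988), 207--241.

\bibitem[GIKR22]{gikr}
B.~Gheorghe, D.~C. Isaksen, A.~Krause, and N.~Ricka,
\emph{$\mathbb{C}$-motivic modular forms}, J. Eur. Math. Soc.
\textbf{24} (2022).

\bibitem[HW22]{hw}
J.~Hahn and D.~Wilson, \emph{Redshift and multiplication for truncated
Brown--Peterson spectra}, Ann. of Math. \textbf{196} (2022).

\bibitem[HPS99]{hps}
M.~J. Hopkins, J.~H. Palmieri, and J.~H. Smith, \emph{Vanishing lines in
generalized Adams spectral sequences are generic}, Geom. Topol.
\textbf{3} (1999), 155--165.

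\bibitem[HS98]{hs}
M.~J. Hopkins and J.~H. Smith, \emph{Nilpotence and stable homotopy
theory II}, Ann. of Math. \textbf{148} (1998), 1--49.

\bibitem[HSt99]{host}
M.~Hovey and N.~P. Strickland, \emph{Morava $K$-theories and
localisation}, Mem. Amer. Math. Soc. \textbf{139} (1999), no.~666.

\bibitem[Kei24]{keidar}
S.~Keidar, \emph{On the telescopic Picard group}, arXiv:2412.07716.

\bibitem[Lur17]{ha}
J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem[MRS01]{mrs}
M.~Mahowald, D.~Ravenel, and P.~Shick, \emph{The triple loop space
approach to the telescope conjecture}, Homotopy methods in algebraic
topology, Contemp. Math., vol.~271, Amer. Math. Soc., 2001, pp.~217--284.

\bibitem[Mat18]{mathew}
A.~Mathew, \emph{Examples of descent up to nilpotence}, Geometric and
topological aspects of the representation theory of finite groups,
Springer, 2018; arXiv:1701.01528.

\bibitem[MNN17]{mnn}
A.~Mathew, N.~Naumann, and J.~Noel, \emph{Nilpotence and descent in
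equivariant stable homotopy theory}, Adv. Math. \textbf{305} (2017),
994--1084.

\bibitem[Mor85]{morava}
J.~Morava, \emph{Noetherian localisations of categories of cobordism
comodules}, Ann. of Math. \textbf{121} (1985), 1--39.

\bibitem[Rog08]{rognes}
J.~Rognes, \emph{Galois extensions of structured ring spectra}, Mem.
Amer. Math. Soc. \textbf{192} (2008), no.~898.

\end{thebibliography}

\end{document}
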